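\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{X}}
\newcommand{\hbeta}{\hat\beta}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\argmin}{argmin}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\begin{document}

\title{The de-sparsified Lasso beyond Gaussian designs:\\ sharp sparsity thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a linear model with $n$ observations, $p\ge n$ variables and sparsity
$s$, where the design covariance is known or has a sparse inverse. For Gaussian
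designs, the de-sparsified Lasso with degrees-of-freedom adjustment is
asymptotically normal whenever $s\log p=o(n)$. For sub-Gaussian designs, the
available guarantee stops at $s=o(n^{1/2}/\log p)$. We close this gap. Over all
sub-Gaussian designs, and within the range $s\log p=o(n)$, the confidence
intervals are uniformly valid if and only if $s=o(n^{2/3}/\log^{1/3}p)$. They
fail beyond this threshold already for a mixture of two centered Gaussians with
identity covariance. The whole Gaussian range is recovered when quadratic forms
of the covariates concentrate, as they do for linear transforms of independent
variables. Both results are cases of one sharp condition. We also justify
simultaneous bootstrap inference in the same ranges, up to logarithmic factors.
\end{abstract}

\section{Introduction}

The de-biased or de-sparsified Lasso \citep{ZZ14,vdG14,JM14} is a standard tool
for tests and confidence intervals in the linear model
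\[
Y=\bx\beta^0+\eps ,
\]
where $\bx$ is an $n\times p$ design matrix and $\beta^0$ has at most $s$
non-zero entries. Its classical justification bounds the remaining bias by
H\"older's inequality and requires $s=o(\sqrt n/\log p)$. The Lasso itself is
consistent under the much weaker condition $s=o(n/\log p)$.

If nothing is known about the covariance $\Sigma$ of the design, this discrepancy
cannot be removed \citep{CG17}. If $\Sigma$ is known, or if $\Sigma^{-1}$ is
sparse, it can be removed for \emph{Gaussian} designs \citep{JM18,BZ22,BZ23}.
Those proofs use that the residual of one covariate is independent of the other
covariates. For a general design it is only uncorrelated with them. It has
remained open whether the de-sparsified Lasso is still valid between the two
sparsity levels when the design is not Gaussian.

We answer this question. The answer depends on a single number $\omega$, the
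largest standard deviation of a normalized quadratic form in $s$ covariates.
Within the range $s\log p=o(n)$, the method with degrees-of-freedom adjustment is
uniformly valid if and only if
\begin{equation}\label{main}
\omega^2 s\log p=o(n^2).
\end{equation}
For many designs $\omega=O(\sqrt s)$, and \eqref{main} is automatic. For the least
favorable sub-Gaussian designs $\omega\asymp s$, and the threshold is
$s\asymp n^{2/3}/\log^{1/3}p$.

\subsection{Related work and our contribution}

\citet{JM18} proved asymptotic normality for Gaussian designs with
$s=o(n/\log^2p)$, under a bound on the $\ell_\infty$ operator norms of inverses
of submatrices of $\Sigma$. \citet{BZ22} showed that general linear contrasts
need a degrees-of-freedom adjustment once $s$ exceeds roughly $n^{2/3}$. With
this adjustment, the Gaussian theory extends to $s\log(p/s)=o(n)$ and to the
regime where $s$, $n$ and $p$ are proportional \citep{BZ22,BZ23,CMW23}. The
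exponent $2/3$ found here has a different cause: it persists \emph{after} the
adjustment, and for $\Sigma=I$.

For non-Gaussian designs, \citet{HS23} obtain universality results in the
proportional regime, with independent entries and coverage averaged over the
coordinates. \citet{Liu24} proves stability formulas for dependent sub-Gaussian
covariates in that regime and points out that distributional limits are open
there. Other recent work weakens the tail assumptions \citep{VO26} or adds
further correction terms \citep{CST26}, and \citet{Li20} reduces the bias under
conditions on signal strength and irrepresentability. With known $\Sigma$, one
can avoid the problem by splitting the sample \citep{CG17,JM18}, but this gives a
different estimator. For the usual full-sample estimator, with arbitrary sparse
$\beta^0$ and general sub-Gaussian rows, the best condition known to us is still
$s=o(\sqrt n/\log p)$. Our results for the adjusted estimator compare as follows.

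\begin{center}
\begin{tabular}{lll}
\hline
Rows of the design & Earlier condition & This paper\\
\hline
sub-Gaussian, with concentrated quadratic forms & $s=o(n^{1/2}/\log p)$ & $s=o(n/\log p)$\\
arbitrary sub-Gaussian & $s=o(n^{1/2}/\log p)$ & $s=o(n^{2/3}/\log^{1/3}p)$, sharp\\
\hline
\end{tabular}
\end{center}

\paragraph{The work of \citet{DBZ17}.}
These authors propose to resample the \emph{entire} de-sparsified
Lasso. The Lasso is refitted on each perturbed sample, so that the non-linear
part of the estimator is taken into account. In their xyz-paired scheme, the
projection scores stay attached to the rows and are not recomputed. Their theory
treats $s=o(\sqrt n/\log p)$, where the non-linear part is negligible from the
outset. We use leave-one-out refitting, which resembles this scheme, to analyze the non-linear
part where it matters. Each row is independent of the fit from which it was
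deleted, and this replaces the independence between columns used in the Gaussian
theory.

The main difficulty is that deleting a row changes the active set of the Lasso.
Our key estimate, Proposition \ref{prop.kink}, shows that on average only
$O(s/\sqrt n)$ variables enter or leave.

Several other ingredients have antecedents. Leave-one-out formulas for the Lasso
are developed by \citet{RM20}, and changes of the active set are studied by
\citet{AZRM24} for Gaussian designs with an added ridge penalty. We use the
second-order Stein argument of \citet{BZ21} and the dyadic moment argument of
\citet{BKZ20}. Our counterexample rests on the leverage bias of misspecified
least squares, cf.\ \citet{CJM19} and \citet{CKR23}.

\section{The model and the estimators}

We observe i.i.d.\ pairs $(x_i,Y_i)\in\R^p\times\R$ with
$Y_i=x_i^T\beta^0+\eps_i$. The matrix $\bx$ has rows $x_i^T$ and columns $X_k$,
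and $\Sigma=\E x_1x_1^T$. We write $|\cdot|$ for the Euclidean norm. Throughout,
$p\ge n$, $\|\beta^0\|_0\le s$, $s\ge2$, and
\[
\rho=\sqrt{s\log(p)/n}.
\]
The Lasso and its residual vector are
\[
\hbeta\in\argmin_b\big\{|Y-\bx b|^2/2+n\lambda\|b\|_1\big\},\qquad r=Y-\bx\hbeta .
\]
The support of $\hbeta$ is $\hat S$, and its cardinality is $\hat s$.

\subsection{The de-sparsified Lasso}

The target is $a^T\beta^0$ for a deterministic unit vector $a$. The choice
$a=e_j$ gives the coefficient $\beta^0_j$. Let $z=\bx\Sigma^{-1}a$ be the score
vector, so that $\E z_ix_i=a$. The plain and the adjusted de-sparsified Lasso are
\[
\hat b^{\,\rm plain}_a=a^T\hbeta+\frac{z^Tr}{n},\qquad
\hat b_a=a^T\hbeta+\frac{z^Tr}{n-\hat s}.
\]
For both we use a heteroscedasticity-robust standard error, as recommended by
\citet{DBZ17}:
\[
\widehat{s.e.}_a=n^{-1}\Big(\sum_iz_i^2r_i^2\Big)^{1/2}.
\]
The confidence interval is the estimate plus or minus
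$\Phi^{-1}(1-\alpha/2)\,\widehat{s.e.}_a$. Unknown $\Sigma$ is treated in
Corollary \ref{cor.node}.

\subsection{Refitting with one row deleted}

Let $\hbeta^{(i)}$ be the Lasso computed without row $i$, with the same penalty
$n\lambda\|b\|_1$. Keeping the scores and refitting the Lasso gives
\[
\hat b_a^{\,\rm loo}=a^T\hbeta+\frac1n\sum_{i=1}^nz_i\big(Y_i-x_i^T\hbeta^{(i)}\big).
\]
This estimator inflates each residual according to its own leverage. The
adjusted estimator $\hat b_a$ uses the average leverage $\hat s/n$ for all rows.

\section{Individual inference}

We make the following assumptions, with a fixed constant $K\ge1$.
\begin{description}
\item[(A1)] The eigenvalues of $\Sigma$ lie in $[1/K,K]$, and
$\E\exp\{(v^Tx_1)^2/K^2\}\le2$ for all unit vectors $v$.
\item[(A2)] Given $x_i$, the error $\eps_i$ has mean zero and a density
$e^{-V_i}$, where $V_i$ is twice continuously differentiable and
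$1/K\le V_i''\le K$. The function $V_i$ may depend on $x_i$.
\item[(A3)] $s\log p=o(n)$, and $\lambda=A\sqrt{\log(p)/n}$ for a fixed
$A\ge A_0(K)$, with $A_0(K)$ sufficiently large.
\end{description}
All $O_P$ bounds in Theorems \ref{th.main}, \ref{th.loo} and \ref{th.sim} are
uniform over $a$, $\beta^0$ and the distributions satisfying the assumptions.
The design enters further only through
\[
\omega^2=\sup_B\Var(x_1^TBx_1).
\]
The supremum is over symmetric matrices $B$ with $\|B\|_{\rm op}\le1$ that vanish
outside $S\times S$ for some $|S|\le s$.

\paragraph{Discussion of the assumptions.}
(A2) covers the Gaussian errors of \citet{JM18} and \citet{BZ22}, and it allows
skewed and heteroscedastic errors. There is no condition on the size of the
non-zero coefficients, and no irrepresentable condition.

Since $|x_1^TBx_1|\le|x_{1,S}|^2$, (A1) always gives $\omega=O(s)$. We have
$\omega=O(\sqrt s)$ in the following two cases.
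\begin{description}
\item[(B1)] $x_1=Fw$ for a matrix $F$ and a vector $w$ of independent
standardized variables with bounded fourth moments. Then
$\Var(x_1^TBx_1)\le C\|F^TBF\|_{\rm HS}^2\le CK^2s$.
\item[(B2)] The law of $x_1$ satisfies a Poincar\'e inequality with bounded
constant. Examples are strongly log-concave laws and Lipschitz images of standard
Gaussian vectors. Then $\Var(x_1^TBx_1)\le C\E|Bx_1|^2\le CKs$.
\end{description}

\subsection{Asymptotic normality}

\begin{theo}\label{th.main}
Assume (A1)--(A3). Then
\begin{align*}
\sqrt n\,(\hat b_a-a^T\beta^0)&=\frac{z^T\eps}{\sqrt n}
 +O_P\Big(\rho+\frac{\omega\sqrt{s\log p}}{n}\Big),\\
\sqrt n\,(\hat b^{\,\rm plain}_a-a^T\beta^0)&=\frac{z^T\eps}{\sqrt n}
 +O_P\Big(\rho+\frac{\sqrt{s^3\log p}}{n}\Big),
\end{align*}
and $n\,\widehat{s.e.}_a^2/\E(z_1^2\eps_1^2)\to1$ in probability. Consequently,
under \eqref{main},
\[
(\hat b_a-a^T\beta^0)/\widehat{s.e.}_a\Longrightarrow\mathcal N(0,1).
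\]
Under (B1) or (B2), this needs no condition on $s$ beyond (A3). For every design
satisfying (A1), it holds for both estimators if $s^3\log p=o(n^2)$.
\end{theo}

\begin{cor}\label{cor.node}
Replace $z$ by $\bx\hat\theta$, where $\hat\theta$ may depend on the data and
$\|\hat\theta-\Sigma^{-1}a\|_1=o_P(1/\sqrt{\log p})$. Then Theorem \ref{th.main}
remains true, with an additional $o_P(1)$ in the two expansions.
\end{cor}

The proofs are in Section \ref{app.main}. For $a=e_j$, let $s_j$ be the number
of non-zero entries of $\Sigma^{-1}e_j$. The nodewise Lasso satisfies
$\|\hat\theta-\Sigma^{-1}e_j\|_1=O_P(s_j\sqrt{\log(p)/n})$ for centered
sub-Gaussian rows \citep[Theorem 2.4]{vdG14}. Thus the corollary covers the usual
procedure with unknown $\Sigma$ as soon as $s_j=o(\sqrt n/\log p)$.

\subsection{Sharpness}

Let $S=\{2,\dots,s+1\}$, $v=s^{-1/2}(1,\dots,1)^T\in\R^s$ and $0<\delta\le1/2$.
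Take a uniform random sign $\zeta$ and an independent $w\sim\mathcal N(0,I_p)$.
Define the coordinates of a generic row $x$ by
\begin{equation}\label{mix}
x_S=\sqrt{1+\delta\zeta}\;w_S,\qquad
x_{\{1\}}=\frac{\zeta-\delta}{2}\,v^Tx_S+\frac{\sqrt{3+\delta^2}}{2}\,w_{\{1\}},
\end{equation}
and let the remaining coordinates be those of $w$. This is an equal mixture of
two centered Gaussian laws.

\begin{theo}\label{th.lower}
The design \eqref{mix} has $\Sigma=I$, satisfies (A1) with an absolute constant,
and has $\omega\le C(\sqrt s+\delta s)$. Assume (A3). Let the errors be
$\mathcal N(0,1)$ and independent of the design, let $\beta^0$ be the indicator
vector of $S$, and let $a=e_1$. Fix $\kappa>0$ and suppose that
$\delta=\kappa n/\sqrt{s^3\log p}\le1/2$. Then
\[
(\hat b_a-\beta^0_1)/\widehat{s.e.}_a+\mu_n\Longrightarrow\mathcal N(0,1)
\]
for deterministic $\mu_n\in[c\kappa,C\kappa]$, where $c,C>0$ do not depend on
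$\kappa$. The same holds for $\hat b_a^{\,\rm plain}$.
\end{theo}

\begin{cor}\label{cor.iff}
Assume (A3), with $K$ at least a suitable absolute constant, and let
$\bar\omega=\bar\omega_n\in(0,\infty]$. The intervals based on $\hat b_a$ have
asymptotic coverage $1-\alpha$, uniformly over all $a$, all $s$-sparse $\beta^0$
and all distributions satisfying (A1), (A2) and $\omega\le\bar\omega$, if and
only if
\[
\min(\bar\omega,s)^2\,s\log p=o(n^2).
\]
For $\bar\omega=\infty$ the condition is $s^3\log p=o(n^2)$, and it is also
necessary and sufficient for $\hat b_a^{\,\rm plain}$.
\end{cor}

The proofs are in Section \ref{app.lower}. If $s^3\log(p)/n^2\to\infty$, then
$\kappa$ can be arbitrarily large, so the worst-case coverage tends to zero. The
proof also shows that $\hbeta_1=\beta_1^0=0$ with probability tending to one. Any
other scalar adjustment of $z^Tr$ therefore rescales the bias and the noise
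together.

\subsection{Refitting removes the threshold}

\begin{theo}\label{th.loo}
Assume (A1) and (A3). In place of (A2), assume only that $\E[\eps_i|x_i]=0$ and
$\E[\exp(\eps_i^2/K^2)|x_i]\le2$. Then, whatever the value of $\omega$,
\[
\sqrt n\,(\hat b_a^{\,\rm loo}-a^T\beta^0)=z^T\eps/\sqrt n+O_P(\rho).
\]
\end{theo}

The proof, in Section \ref{app.loo}, is also the first step towards Theorem
\ref{th.main}. Together, Theorems \ref{th.lower} and \ref{th.loo} show that the
failure is caused by the use of one common leverage for all rows.

\section{Simultaneous inference}

Write $\hat b_j$ and $z_{ij}$ for $\hat b_a$ and $z_i$ when $a=e_j$, with
$\Sigma$ known. Let $W_1,\dots,W_n$ be i.i.d.\ standard Gaussian multipliers,
independent of the data, and let $\PP^*$ denote probability given the data. For
calibration we use the multiplier bootstrap of the linear term, as in
\citet{ZC17}.

\begin{theo}\label{th.sim}
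Assume (A1)--(A3) and $s\ge\log n$. Then
\[
\max_{j\le p}\Big|\sqrt n(\hat b_j-\beta_j^0)-\frac1{\sqrt n}\sum_iz_{ij}\eps_i\Big|
=O_P\Big(\rho\log^{5/2}(p)\log(n)+\frac{\omega\sqrt s\log p}{n}\Big).
\]
If also $s\log^7(p)\log^2(n)=o(n)$ and $\omega^2s\log^3p=o(n^2)$, then
\[
\sup_{t}\Big|\PP\Big[\max_{j\le p}\sqrt n|\hat b_j-\beta^0_j|\le t\Big]
-\PP^*\Big[\max_{j\le p}\Big|\frac1{\sqrt n}\sum_iW_iz_{ij}r_i\Big|\le t\Big]\Big|=o_P(1).
\]
\end{theo}

The proof is in Section \ref{app.sim}. For $p$ polynomial in $n$, and up to
logarithmic factors, simultaneous intervals are thus valid for $s$ up to $n$
under (B1) or (B2), and up to $n^{2/3}$ in general. The results of \citet{ZC17}
and \citet{DBZ17}, which do not assume $\Sigma$ known, require $s$ below
$n^{1/2}$.

\section{Further considerations}

\subsection{Limitations}

We use the conventional tuning $\lambda\asymp\sqrt{\log(p)/n}$ and the range
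$s\log p=o(n)$. This agrees with the range $s\log(p/s)=o(n)$ of the Gaussian
theory when $p\ge n^{1+c}$ for some $c>0$. It excludes the proportional regime.
The smoothness in (A2) is used to compare $\hat b_a$ with $\hat b_a^{\,\rm loo}$,
and we do not know whether Theorem \ref{th.main} holds for discrete errors. The
logarithmic factors in Theorem \ref{th.sim} are not claimed to be optimal.

\subsection{Conclusions}

The de-sparsified Lasso remains valid well beyond sparsity $\sqrt n$ for every
well-conditioned sub-Gaussian design whose scores are known or can be estimated.
How far it remains valid is determined by the variability of the leverages,
through \eqref{main}. When the rows come from subpopulations with different
scales, the degrees-of-freedom adjustment can be insufficient, and
leave-one-out residuals restore validity.

\appendix
\section{Appendix}

The upper bounds follow from five propositions. The first two set up an event on
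which all Lasso fits are well behaved. The third treats the refitted estimator,
the fourth counts changes of the active set, and the fifth combines them.

Constants $c,C$ depend only on $K$ and $A$, and $n$ is large enough for $\rho$ to
be small. Put $L=\log p$. We treat two families $\cA$ of directions at once:
\begin{itemize}
\item $\cA$ consists of one unit vector, and $\ell=\Lambda=1$;
\item $\cA=\{e_1,\dots,e_p\}$, $s\ge\log n$, $\ell=L^{1/2}$ and
$\Lambda=L^{5/2}\log n$.
\end{itemize}
The dependence on $a\in\cA$ is usually suppressed. Let
$\bar z_i=1+\max_a|z_i|$, so that $\|\bar z_i\|_{L^4}\le C\ell$. A superscript
$(i)$ or $(ik)$ indicates that these rows are deleted. We write
\[
h=\hbeta-\beta^0,\qquad c_i=x_i^Th^{(i)},\qquad g=na-\bx^Tz .
\]

We use two standard facts.

(F1) The residual $r$ is the projection of $Y$ onto
$\{u:\|\bx^Tu\|_\infty\le n\lambda\}$ \citep{TT12}. Hence $r$ and $\bx h$ are
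unique, and they are 1-Lipschitz functions of $\eps$ on all of $\R^n$.

(F2) A density $f=e^{-V}$ on $\R$ with $1/K\le V''\le K$ and mode $\mu$ satisfies
\[
ce^{-K(t-\mu)^2/2}\le f(t)\le Ce^{-(t-\mu)^2/(2K)},
\]
with constants depending only on $K$. If its mean is zero, then $|\mu|\le C$. In
particular, the errors in (A2) are conditionally sub-Gaussian. Given $\bx$, their
joint law satisfies $\Var(\phi)\le K\E|\nabla\phi|^2$, and 1-Lipschitz functions
satisfy $\PP[|\phi-\E\phi|>t]\le2e^{-t^2/(2K)}$ \citep[Chapters 4 and 5]{BGL14}.

\subsection{The Lasso on a regular event}

Let $M=\lceil2400K^2\rceil$. Call a sample, with at most two rows deleted,
\emph{regular} if its design satisfies
\begin{equation}\label{D}
\frac{n|u|^2}{2K}\le|\bx u|^2\le2Kn|u|^2\ \text{ whenever }\|u\|_1\le\sqrt{Ms}\,|u|,
\qquad \max_i\max_{|S|\le Ms}|x_{i,S}|\le C_0\sqrt{sL},
\end{equation}
and its error vector lies in the convex set
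\[
\cY=\Big\{\eps:\max_{|S|\le s}|\bx_S^T\eps|\le n\lambda\sqrt s/8\Big\}.
\]
The first part of \eqref{D} applies in particular to all $Ms$-sparse $u$. The
constant $C_0$ is chosen in Proposition \ref{prop.event}.

\begin{prop}\label{prop.lasso}
For a regular sample the Lasso is unique, $|h|\le C\rho$,
$|\bx h|\le C\rho\sqrt n$, and
\begin{equation}\label{count}
\hat s\le N(\eps):=\#\{k:|X_k^Tr|\ge n\lambda/2\}\le Ms/4 .
\end{equation}
On $\cY$, the map $\eps\mapsto h$ is $Cn^{-1/2}$-Lipschitz. If the sample remains
regular after row $i$ is deleted, then
\begin{equation}\label{stab}
|h-h^{(i)}|\le C\rho n^{-1/2}|\eps_i-c_i| .
\end{equation}
\end{prop}

\begin{proof}
Apart from its $s$ largest entries, $\bx^T\eps$ has entries at most $n\lambda/8$
in absolute value. Thus $\eps^T\bx h\le(n\lambda/8)(\sqrt s|h|+\|h\|_1)$. The
Karush--Kuhn--Tucker (KKT) conditions give
\[
|\bx h|^2\le\eps^T\bx h+n\lambda(\|\beta^0\|_1-\|\hbeta\|_1)
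\le n\lambda\big(\tfrac{17}{8}\sqrt s|h|-\tfrac78\|h\|_1\big).
\]
So $\|h\|_1\le3\sqrt s|h|$. By \eqref{D}, $|h|\le6K\lambda\sqrt s$ and
$|\bx h|^2\le18Kn\lambda^2s$.

All but $s$ of the indices counted by $N(\eps)$ satisfy
$|X_k^T\bx h|\ge n\lambda/4$. For any set $S$ of at most $Ms$ such indices,
$|S|n^2\lambda^2/16\le2Kn|\bx h|^2$, so $|S|\le576K^2s$. This proves
\eqref{count}. Every solution is supported on the indices counted by $N(\eps)$.
The corresponding columns are linearly independent, which gives uniqueness.

The difference of two Lasso fits on regular samples is $Ms$-sparse. The Lipschitz
bound therefore follows from (F1) and \eqref{D}. Finally, let $u=h-h^{(i)}$.
Subtracting the two KKT conditions and using monotonicity of the subdifferential,
we get $|\bx^{(i)}u|^2\le r_ix_i^Tu$. Since $r_i=\eps_i-c_i-x_i^Tu$, this reads
$|\bx u|^2\le(\eps_i-c_i)x_i^Tu$. Now \eqref{D} gives \eqref{stab}.
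\end{proof}

For $|S|\le Ms$, let $H(S)$ be the projection onto the column space of $\bx_S$.
Let $\Omega(S)$ be $(\bx_S^T\bx_S)^{-1}$, padded with zeros to a $p\times p$
matrix. Under \eqref{D}, $0\preceq\Omega(S)\preceq(2K/n)I$. Adding one index to
$S$, or deleting one row, changes $\Omega(S)$ by a matrix of rank at most one.
Also
\begin{equation}\label{lev}
H_{ii}(S)=\frac{q_i(S)}{1+q_i(S)},\qquad q_i(S)=x_i^T\Omega^{(i)}(S)x_i .
\end{equation}

Let $\cE$ be the event on which all of the following hold, with $C$ large enough:
\begin{enumerate}
\item[(i)] the full sample and all samples with one row deleted are regular, and
$2\eps\in\cY$;
\item[(ii)] $\max_a\|g\|_\infty\le C\sqrt{nL}$, $\max_i|\eps_i|\le C\sqrt L$ and
$\max_i|c_i|\le\sqrt L$;
\item[(iii)] $|H_{ii}(S)-H_{ii}(\hat S^{(i)})|\le C|S\triangle\hat S^{(i)}|L/n$
for all $i$ and all $|S|\le Ms/4$.
\end{enumerate}

\begin{prop}\label{prop.event}
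Make the assumptions of Theorem \ref{th.loo}, and fix $\gamma\ge2$ depending only
on $K$. For $C_0$ and $A_0$ large enough, any given sample with at most two rows
deleted is regular with probability at least $1-p^{-(\gamma+1)s}$. Moreover,
$\PP[\cE^c]\le Cp^{-\gamma}$.
\end{prop}

\begin{proof}
Consider a design with $m\in\{n-2,n-1,n\}$ rows. The unit vectors $u$ in
\eqref{D} form a set of Gaussian width at most $C\sqrt{sL}$. By the matrix
deviation inequality \citep[Section 9.1]{Ver18}, with probability at least
$1-2e^{-t^2}$ they all satisfy
\[
\big||\bx u|-\sqrt m|\Sigma^{1/2}u|\big|\le C(\sqrt{sL}+t).
\]
Taking $t=c\sqrt n$ gives the first part of \eqref{D} with the required
probability, since $sL=o(n)$.

For a fixed projection $P$ of rank $m$, a net argument gives
\begin{equation}\label{net}
\PP[|Px_i|>t]\le2\cdot5^me^{-t^2/(4K^2)} .
\end{equation}
A union bound over $i$ and $S$ yields the second part of \eqref{D}. Given a
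design satisfying \eqref{D}, the same argument applied to $\bx_S^T\eps$ shows
that $\PP[2\eps\notin\cY\,|\,\bx]\le2(5p)^se^{-c'A^2sL}$, with $c'$ depending
only on $K$. This proves the first claim and handles (i).

For (ii), the entries of $g$ are sums of centered sub-exponential variables, so
Bernstein's inequality applies. The $\eps_i$ are sub-Gaussian. Given a regular
sample without row $i$, the variable $c_i$ has sub-Gaussian norm at most
$C\rho=o(1)$.

For (iii), condition on such a sample. If $|S\triangle\hat S^{(i)}|=m\ge1$, then
$\Omega^{(i)}(S)-\Omega^{(i)}(\hat S^{(i)})$ has rank at most $m$ and norm at
most $2K/n$. By \eqref{net}, $|q_i(S)-q_i(\hat S^{(i)})|\le CmL/n$ except with
probability $p^{-(\gamma+2)m}$. There are at most $p^m$ such sets. Sum over $m$
and $i$, and use \eqref{lev}.
\end{proof}

Below, a tilde on $h^{(i)}$ or $h^{(ik)}$ means that the vector is set to zero
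when its sample is not regular. These vectors always have norm at most $C\rho$.

\subsection{Proof of Theorem \ref{th.loo} for the refitted estimator}\label{app.loo}

By definition,
\[
\sqrt n(\hat b_a^{\,\rm loo}-a^T\beta^0)-\frac{z^T\eps}{\sqrt n}
=U:=\frac1{\sqrt n}\sum_i(a^Th-z_ic_i).
\]
Theorem \ref{th.loo} is therefore a consequence of the next proposition.

\begin{prop}\label{prop.loo}
Under the assumptions of Theorem \ref{th.loo},
$\E[\max_a|U|\one_\cE]\le C\rho\Lambda$.
\end{prop}

\begin{proof}
Put $\xi_i=(z_ix_i-a)^T\tilde h^{(i)}$ and
$\xi_{ik}=(z_ix_i-a)^T\tilde h^{(ik)}$ for $k\ne i$. Both have mean zero when row
$i$ is integrated out, and $\xi_{ik}$ does not depend on row $k$. On $\cE$,
\[
U=-n^{-1/2}\sum_i\xi_i+n^{-1/2}\sum_ia^T(h-h^{(i)}).
\]
By \eqref{stab}, the last term is at most $C\rho n^{-1}\sum_i|\eps_i-c_i|$ in
absolute value, for every $a$. Its expectation on $\cE$ is at most $C\rho$.

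Take $q=2$ for a single direction, and $q=L$ for all coordinates. In both cases
$p^{-s/q}\le n^{-1}$. For fixed $u$ we have
$\|(z_ix_i-a)^Tu\|_{L^q}\le Cq|u|$. Apply \eqref{stab} to the sample without row
$i$, and use Proposition \ref{prop.event} for the irregular samples. This gives
\begin{equation}\label{xi}
\|\xi_i\|_{L^q}\le Cq\rho,\qquad
\|\xi_i-\xi_{ik}\|_{L^q}\le b_q:=Cq^{3/2}\rho/\sqrt n .
\end{equation}
For $i\neq k$ we have
$\E\xi_i\xi_k=\E(\xi_i-\xi_{ik})(\xi_k-\xi_{ki})\le b_2^2$, because the other
three products have mean zero. Hence $\E(\sum_i\xi_i)^2\le Cn\rho^2$. This proves
the claim for a single direction.

For all coordinates we follow \citet{BKZ20}. We use the inequality
$\|\sum_kd_k\|_{L^q}^2\le q\sum_k\|d_k\|_{L^q}^2$ for martingale differences
\citep{Rio09}. For $l=0,\dots,\lceil\log_2n\rceil$, split the rows into
consecutive blocks of size $2^l$, the last one possibly shorter. Let $\xi_i^l$ be
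$\xi_i$ with all other rows in the block of $i$ integrated out.

The difference $\xi_i^l-\xi_i^{l+1}$ is a sum of at most $2^l$ martingale
differences, each of norm at most $2b_q$. So its norm is at most
$2\sqrt{q2^l}\,b_q$. As $i$ ranges over one block of level $l$, these differences
are independent and centered given the rows outside the block. Their sum has norm
at most $2q2^lb_q$, so each level contributes at most $Cqnb_q$. At the top level,
the $\xi_i^l$ are independent and centered. Altogether,
\[
\Big\|n^{-1/2}\sum_i\xi_i\Big\|_{L^q}\le Cq^{3/2}\rho+Cq\sqrt n\,b_q\log n
\le C\rho\Lambda .
\]
Taking the maximum over $p$ directions costs a factor $p^{1/q}=e$.
\end{proof}

\subsection{Counting changes of the active set}

From now on we assume (A1)--(A3). Fix $\bx$ and regard the Lasso as a function of
$\eps$. The boundary at which variable $k$ enters or leaves is contained in
\[
\Gamma_k=\{\eps\in\cY:\ \hbeta_k=0,\ |X_k^Tr|=n\lambda\}.
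\]
Let $\eps[i,t]$ be $\eps$ with its $i$th entry replaced by $t$. Define
\[
J_i=\sum_{k=1}^p\ \sum_{u}\ (1+|\eps_i-u|),
\]
where the inner sum is over all $u$ in the closed interval between $c_i$ and
$\eps_i$ for which $\eps[i,u]\in\Gamma_k$. Put $H_i=H_{ii}(\hat S^{(i)})$ if the
sample without row $i$ is regular, and $H_i=0$ otherwise. Neither $c_i$ nor $H_i$
depends on $\eps_i$.

\begin{prop}\label{prop.kink}
On $\cE$, we have $|\hat S\triangle\hat S^{(i)}|\le J_i$ and
\begin{equation}\label{path}
r_i=(\eps_i-c_i)(1-H_i)+\chi_i,\qquad|\chi_i|\le CJ_iL/n .
\end{equation}
Furthermore,
\begin{equation}\label{kink}
\E\Big[\one_\cE\sum_i\bar z_i(1+|c_i|)J_i\Big]\le C\ell s\sqrt n .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: deleting a row along a path.}
Let $t$ run from $c_i$ to $\eps_i$. On $\cE$, the path $\eps[i,t]$ stays in $\cY$.
Indeed, $2\eps\in\cY$, and for $|S|\le s$,
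\[
|x_{i,S}||t-\eps_i|\le C\sqrt sL=o(n\lambda\sqrt s).
\]
At $t=c_i$, the $i$th response equals $x_i^T\hbeta^{(i)}$. So $\hbeta^{(i)}$
satisfies the KKT conditions of the full problem, and the $i$th residual is zero.

The set of $\eps\in\cY$ with a given sign vector of $\hbeta$ is convex, by the
KKT conditions. On such a set, with support $S$,
\begin{equation}\label{affine}
r=(I-H(S))Y+n\lambda\bx_S(\bx_S^T\bx_S)^{-1}\mathrm{sign}(\hbeta_S).
\end{equation}
Writing $S(t)$ for the support along the path, we obtain
\[
r_i=\int_{c_i}^{\eps_i}\{1-H_{ii}(S(t))\}\,dt .
\]
If $k\in S(t)\triangle S(c_i)$, then by continuity the path meets $\Gamma_k$
between $c_i$ and $t$. This and (iii) give the first two claims.

\emph{Step 2: the geometry of $\Gamma_k$.}
Condition on $\bx$. We may assume that $\bx$ and all $\bx^{(i)}$ satisfy
\eqref{D}, since otherwise $\cE$ does not occur. By \eqref{affine}, $\Gamma_k$ is
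a finite disjoint union of Borel subsets of hyperplanes. Their unit normals $\nu$
are proportional to $(I-H(S))X_k$, with $k\notin S$ and $|S|\le Ms/4$. With
$v_k=X_k/|X_k|$, \eqref{D} gives
\begin{equation}\label{angle}
|\nu^Tv_k|=|(I-H(S))X_k|/|X_k|\ge1/(2K).
\end{equation}

Each line in direction $v_k$ meets $\Gamma_k$ at most twice. To see this, let
$\eps\in\Gamma_k$ with $X_k^Tr=n\lambda$, and let $t>0$. Then $\hbeta+te_k$ solves
the Lasso problem at $\eps+tX_k$, with the same residual. Its $k$th coefficient is
positive, so $\eps+tX_k\notin\Gamma_k$ by uniqueness on $\cY$. Thus the line
contains at most one point of $\Gamma_k$ with $X_k^Tr=n\lambda$. The negative
sign is treated in the same way.

For a unit vector $v$ and a Borel function $\phi\ge0$, a linear change of
variables on each hyperplane gives
\begin{equation}\label{area}
\int_{v^\perp}\ \sum_{t:\,y+tv\in\Gamma_k}\phi(y+tv)\,dy
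=\int_{\Gamma_k}\phi\,|\nu^Tv|\,d\sigma ,
\end{equation}
where $\sigma$ is surface measure. We apply this first in the coordinate
directions, and then in the direction $v_k$.

\emph{Step 3: from crossings to surface integrals.}
Let $f_i$ be the conditional density of $\eps_i$, with mode $\mu_i$, and let
$f=\prod_if_i$. For all real $u$ and $t_*$,
\begin{equation}\label{haz}
(1+|t_*|)\int(1+|t-u|)\one\{u\text{ lies between }t_*\text{ and }t\}f_i(t)\,dt
\le Ce^{C_1t_*^2}f_i(u),
\end{equation}
where $C_1$ depends only on $K$. If $u>\max(t_*,\mu_i)$, this follows from
$f_i(t)\le f_i(u)e^{-(t-u)^2/(2K)}$ for $t\ge u$. The case $u<\min(t_*,\mu_i)$ is
symmetric. In the remaining case $|u-\mu_i|\le|t_*|+C$. The left side is then at
most $C(1+|t_*|)^2$, and the lower bound in (F2) applies.

We now fix $\gamma=2+4C_1$ in Proposition \ref{prop.event}, and also require
$A_0^2\ge64K^2\gamma$.

By Proposition \ref{prop.lasso} and \eqref{D}, $c_i$ is a $C\rho$-Lipschitz
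function of $\eps^{(i)}\in\cY^{(i)}$. Extend $\min(|c_i|,\sqrt L)$ to a
$C\rho$-Lipschitz function $d_i:\R^n\to[0,\sqrt L]$ that does not depend on
$\eps_i$. On $\cE$ we have $d_i=|c_i|$. Put
\[
\Psi_m=\Big(\sum_i\bar z_i^2e^{mC_1d_i^2}\Big)^{1/2},\qquad m=2,4.
\]
Bound $\one_\cE$ by the indicator of
$\{\eps^{(i)}\in\cY^{(i)},\,|c_i|\le\sqrt L\}$, and integrate out $\eps_i$ using
\eqref{haz} with $t_*=c_i$. Then apply \eqref{area} in the $i$th coordinate
direction, followed by the Cauchy--Schwarz inequality in $i$. This gives
\begin{equation}\label{surf}
\E\Big[\one_\cE\sum_i\bar z_i(1+|c_i|)J_i\,\Big|\,\bx\Big]
\le C\sum_k\int_{\Gamma_k}\sum_i\bar z_ie^{C_1d_i^2}|\nu_i|\,f\,d\sigma
\le C\sum_k\int_{\Gamma_k}\Psi_2f\,d\sigma .
\end{equation}

\emph{Step 4: only $O(s)$ boundaries contribute.}
Consider a line $y+tv_k$ with $y\perp v_k$, and let $\varphi$ be the conditional
density of $t$ on it. We have $1/K\le(-\log\varphi)''\le K$, so (F2) applies. Let
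$\mu$ be the mode of $\varphi$, let $t_0$ be a point where the line meets
$\Gamma_k$, and let $|t-\mu|\le1$. Then
\[
\varphi(t)\ge c,\qquad \varphi(t_0)\le Ce^{-(t-t_0)^2/(4K)},\qquad
\Psi_2(t_0)\le\Psi_4(t)e^{C\rho^2(t-t_0)^2}.
\]
The last bound uses $d_i(t_0)^2\le2d_i(t)^2+C\rho^2(t-t_0)^2$. Since $\rho$ is
small,
\[
\Psi_2(t_0)\varphi(t_0)\le C\Psi_4(t)\varphi(t)e^{-(t-t_0)^2/(8K)} .
\]
If $|t-t_0|\le n\lambda/(2|X_k|)$, then $|X_k^Tr(t)|\ge n\lambda/2$ by (F1).
Otherwise $(t-t_0)^2\ge A^2L/(8K)$, and the exponential factor is at most
$p^{-\gamma}$.

Average over $|t-\mu|\le1$ and integrate over the lines. By \eqref{angle},
\eqref{area} and the bound of two crossings per line,
\[
\int_{\Gamma_k}\Psi_2f\,d\sigma
\le C\,\E\big[\Psi_4\big(\one\{|X_k^Tr|\ge n\lambda/2\}+p^{-\gamma}\big)\,\big|\,\bx\big].
\]
Sum over $k$. On $\cE$ use \eqref{count}. On $\cE^c$ use $N(\eps)\le p$ and
$\Psi_4\le p^{2C_1}|\bar z|$. By \eqref{surf}, the left side of \eqref{kink} is
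at most
\[
Cs\Big(n\,\E\,\bar z_1^2\exp\{4C_1(x_1^T\tilde h^{(1)})^2\}\Big)^{1/2}
+Cp^{1+2C_1}\big(\E|\bar z|^2\,\PP[\cE^c]\big)^{1/2}.
\]
The vector $\tilde h^{(1)}$ is independent of $x_1$ and has norm $o(1)$. By (A1)
and the Cauchy--Schwarz inequality, the first term is at most $C\ell s\sqrt n$.
The second is at most $C\ell\sqrt n$, by the choice of $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{th.main} and Corollary \ref{cor.node}}\label{app.main}

Define
\[
R=\frac{z^Tr-z^T\eps+(n-\hat s)a^Th}{\sqrt n}=\frac{(g-\hat sa)^Th}{\sqrt n},
\qquad \vartheta=\rho\Big(\Lambda+\frac{\ell\omega}{\sqrt n}\Big).
\]

\begin{prop}\label{prop.R}
Under (A1)--(A3), $\E[\max_a|R|\one_\cE]\le C\vartheta$.
\end{prop}

\begin{proof}
\emph{Step 1: the leverages are nearly equal.}
Put
\[
\tau=\tr\{\Sigma\Omega(\hat S)\},\qquad \eta=\frac{\tau}{1+\tau},\qquad
\tau_i=\tr\{\Sigma\Omega^{(i)}(\hat S^{(i)})\}.
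\]
Let $D_i=|q_i(\hat S^{(i)})-\tau_i|$ if the sample without row $i$ is regular,
and $D_i=0$ otherwise. Given that sample, $\tau_i$ is the mean of
$q_i(\hat S^{(i)})$. Split $\hat S^{(i)}$ into a bounded number of groups of size
at most $s/2$. This writes $\Omega^{(i)}(\hat S^{(i)})$ as a sum of boundedly
many symmetric matrices, each of norm at most $2K/n$ and supported on at most $s$
coordinates. Hence $\E D_i^2\le C\omega^2/n^2$.

On $\cE$, the matrix $\Omega^{(i)}(\hat S^{(i)})-\Omega(\hat S)$ has rank at most
$J_i+1$, so $|\tau_i-\tau|\le C(J_i+1)/n$. By \eqref{lev} and (iii),
\begin{equation}\label{Hi}
|H_i-\eta|\le D_i+C(J_i+1)/n,\qquad |H_{ii}(\hat S)-\eta|\le D_i+C(LJ_i+1)/n .
\end{equation}
Since $\hat s=\sum_iH_{ii}(\hat S)$, \eqref{kink} gives
\begin{equation}\label{shat}
\E[|\hat s-n\eta|\one_\cE]\le C(\omega+1+\ell sL/\sqrt n).
\end{equation}

\emph{Step 2: decomposition.}
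Let $T=n^{-1/2}\sum_iz_i\eps_iH_i$. Then $\E[T|\bx]=0$, because $H_i$ does not
depend on $\eps_i$. By \eqref{path}, on $\cE$,
\[
R+T=(1-\eta)U+\frac1{\sqrt n}\sum_iz_ic_i(H_i-\eta)
+\frac1{\sqrt n}\sum_iz_i\chi_i+\frac{(n\eta-\hat s)a^Th}{\sqrt n}.
\]
We bound the expected maximum of the absolute value of each term on $\cE$.
\begin{itemize}
\item The first contributes at most $C\rho\Lambda$, by Proposition
\ref{prop.loo}.
\item The second contributes at most $C\ell\{\rho(\omega+1)/\sqrt n+s/n\}$, by
\eqref{Hi}, \eqref{kink} and
$\E[\bar z_i|x_i^T\tilde h^{(i)}|D_i]\le C\ell\rho\omega/n$.
\item The third contributes at most $C\ell sL/n=C\ell\rho^2$, by \eqref{path} and
\eqref{kink}.
\item The fourth contributes at most $C\rho\{(\omega+1)/\sqrt n+\ell\rho^2\}$, by
\eqref{shat}.
\end{itemize}
Since $\ell\le\Lambda$,
\begin{equation}\label{RT}
\E[\max_a|R+T|\one_\cE]\le C\vartheta .
\end{equation}

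\emph{Step 3: $R$ concentrates given the design.}
In this step all moments are conditional on $\bx$. We first control $\hat s$ by
the argument of \citet{BZ21}. The map $F(\eps)=\bx h(\eps)-\bx h(0)$ is
1-Lipschitz, so $|F|\le|\eps|$. By \eqref{affine}, $\dv F=\hat s$ almost
everywhere on $\cY$. Let $\psi=(V_i'(\eps_i))_{i\le n}$. Two integrations by
parts give
\[
\E(\psi^TF-\dv F)^2=\E\Big[\sum_iV_i''F_i^2+\tr\{(\nabla F)^2\}\Big]\le Cn .
\]
The identity holds for smooth Lipschitz maps and extends to $F$ by mollification.
By (F2), $\Var(\psi^TF)\le C\E(|F|^2+|\psi|^2)\le Cn$. Hence
$\Var(\dv F)\le Cn$. The number $\bar s=\min(\E\dv F,Ms)$ depends only on $\bx$,
and $\E[|\hat s-\bar s|\one_\cE]\le C\sqrt n$. It is non-negative because $F$ is
monotone, by (F1).

Let $\bar R=n^{-1/2}(g-\bar sa)^Th$. Since $|h|\le C\rho$ on $\cE$,
$\E[\max_a|R-\bar R|\one_\cE]\le C\rho$. Now consider a design for which $\cE$
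can occur. Differences of $h$ on $\cY$ are $Ms$-sparse, so by Proposition
\ref{prop.lasso} and (ii), $\bar R$ is Lipschitz on $\cY$ with constant
\[
C(\sqrt s\|g\|_\infty+s)/n\le C\rho .
\]
Extend $\bar R$ to $\R^n$ with the same constant, and let $m_a(\bx)$ be the mean
of the extension. For all other designs put $m_a=0$. The concentration inequality
in (F2) gives
\begin{equation}\label{Rm}
\E[\max_a|R-m_a|\one_\cE]\le C\rho\ell .
\end{equation}

\emph{Step 4: the center is small.}
By \eqref{RT} and \eqref{Rm}, $\E[\max_a|T+m_a|\one_\cE]\le C\vartheta$
unconditionally. Since $\E[T|\bx]=0$,
\[
m_a\PP[\cE|\bx]=\E[(T+m_a)\one_\cE|\bx]+\E[T\one_{\cE^c}|\bx].
\]
Take absolute values, the maximum over $a$, and expectations. As $0\le H_i\le1$,
\[
\E[\max_a|m_a|\one_\cE]\le C\vartheta+C\ell\sqrt n\,\PP[\cE^c]^{1/2}\le C\vartheta .
\]
Together with \eqref{Rm}, this proves the proposition.
\end{proof}

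\paragraph{Proof of Theorem \ref{th.main}.}
We have the identities
\begin{equation}\label{ident}
\sqrt n(\hat b_a-a^T\beta^0)=\frac n{n-\hat s}\Big(\frac{z^T\eps}{\sqrt n}+R\Big),\qquad
\sqrt n(\hat b_a^{\,\rm plain}-a^T\beta^0)=\frac{z^T\eps}{\sqrt n}+R+\frac{\hat s\,a^Th}{\sqrt n}.
\end{equation}
On $\cE$, $\hat s\le Cs$ and $|a^Th|\le C\rho$. Also $z^T\eps/\sqrt n=O_P(1)$ and
$\omega\le Cs$. Both expansions now follow from Proposition \ref{prop.R}.

By \eqref{D} and \eqref{stab}, on $\cE$,
\[
|r_i-\eps_i|=|x_i^Th|\le|c_i|+C\rho^2|\eps_i-c_i| .
\]
Hence $n^{-1}\sum_iz_i^2(r_i-\eps_i)^2=O_P(\rho^2)$. The variables $z_i\eps_i$ are
i.i.d.\ and centered, and they have bounded fourth moments. By (A1) and (F2),
their variance is bounded away from zero. Chebyshev's inequality and Lyapunov's
theorem give the remaining claims. \hfill$\Box$

\paragraph{Proof of Corollary \ref{cor.node}.}
Let $u=\hat\theta-\Sigma^{-1}a$. The KKT conditions give
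$|u^T\bx^Tr|/\sqrt n\le A\sqrt L\|u\|_1=o_P(1)$. Moreover,
$\max_i|x_i^Tu|=O_P(\sqrt L)\|u\|_1=o_P(1)$ and $|r|=O_P(\sqrt n)$. So
$\sqrt n\,\widehat{s.e.}_a$ also changes by $o_P(1)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{th.sim} for simultaneous inference}\label{app.sim}

The first claim follows from \eqref{ident} and Proposition \ref{prop.R} with
$\cA=\{e_1,\dots,e_p\}$, since
$\max_j|n^{-1/2}\sum_iz_{ij}\eps_i|=O_P(\sqrt L)$ by Bernstein's inequality.
Under the additional conditions, the remainder is $o_P(L^{-1/2})$ and
$\rho L^3\to0$.

The variables $z_{ij}\eps_i$ have bounded sub-exponential norms and variances
bounded away from zero. Let $Z$ be a centered Gaussian vector with the covariance
of $(z_{1j}\eps_1)_{j\le p}$. By Proposition 2.1 of \citet{CCK17}, the normalized
sum and $Z$ assign probabilities to rectangles that differ by
$O\{(L^7/n)^{1/6}\}=o(1)$. By Nazarov's inequality (their Lemma A.1),
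$\|Z\|_\infty$ falls in an interval of length $t$ with probability at most
$Ct\sqrt L$. Thus the Kolmogorov distance between
$\max_j\sqrt n|\hat b_j-\beta_j^0|$ and $\|Z\|_\infty$ tends to zero.

Under $\PP^*$, the bootstrap vector is Gaussian with covariances
$n^{-1}\sum_iz_{ij}z_{ik}r_i^2$. Replacing $r_i$ by $\eps_i$ changes these by at
most
\[
\max_{i,j}z_{ij}^2\;n^{-1}|\bx h|\,|r+\eps|=O_P(L\rho).
\]
By Nemirovski's inequality, the resulting averages differ from their means by
$O_P(L^{3/2}/\sqrt n)$, uniformly in $j,k$. So the largest covariance error is
$\Delta=O_P(L\rho)=o_P(L^{-2})$. By Lemma 3.1 of \citet{CCK13}, the Kolmogorov
distance between the two Gaussian maxima is at most
$C\Delta^{1/3}\{1\vee\log(2p/\Delta)\}^{2/3}=o_P(1)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{th.lower} and Corollary \ref{cor.iff}}\label{app.lower}

\emph{The design.}
The identity
\begin{equation}\label{zeta}
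(\zeta-\delta)(1+\delta\zeta)=(1-\delta^2)\zeta
\end{equation}
shows that $\Sigma=I$. The two conditional covariances $\Sigma_\pm$ have bounded
norms, which gives (A1). Their difference is $2\delta$ times the identity on $S$,
plus a matrix of bounded norm and rank at most two. Conditioning on $\zeta$, we
find for $B$ as in the definition of $\omega$ that
\[
\Var(x^TBx)\le Cs+\tfrac14\{\tr B(\Sigma_+-\Sigma_-)\}^2\le C(s+\delta^2s^2).
\]

\emph{A least squares bias.}
Here $z=X_1$. Let $G=\bx_S^T\bx_S$ and $D=v^TG^{-1}\bx_S^Tz$. We claim that
\begin{equation}\label{Dclaim}
D=-m_n+O_P(n^{-1/2})\quad\text{for a deterministic }m_n\asymp\delta s/n .
\end{equation}
The event $\mathcal F=\{(n/4)I\preceq G\preceq2nI\}$ has probability
$1-O(e^{-cn})$, and so does its version $\mathcal F^{(i)}$ without row $i$. The
independent Gaussian part of $z$ therefore contributes $O_P(n^{-1/2})$ to $D$.
The remaining part is $z_i^0=(\zeta_i-\delta)v^Tx_{i,S}/2$. It contributes
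$D_0=v^T\hat u$, where
\[
\hat u=G^{-1}\bx_S^Tz^0=\tfrac12G^{-1}G'v,\qquad
G'=\sum_i(\zeta_i-\delta)x_{i,S}x_{i,S}^T .
\]
On $\mathcal F$, $|\hat u|\le C$. The least squares deletion formula reads
\[
D_0-D_0^{(i)}
=\frac{v^T(G^{(i)})^{-1}x_{i,S}\,(z_i^0-x_{i,S}^T\hat u^{(i)})}{1+q_i(S)} .
\]
Hence $\E(D_0\one_{\mathcal F}-D_0^{(i)}\one_{\mathcal F^{(i)}})^2\le C/n^2$. The
Efron--Stein inequality gives $\Var(D_0\one_{\mathcal F})\le C/n$.

The law of $(G,G')$ is invariant under simultaneous orthogonal conjugation. Also
$\tr(G^{-1}G')=\sum_i(\zeta_i-\delta)H_{ii}(S)$, which is at most $2s$ in absolute
value. Therefore
\[
\E[D_0\one_{\mathcal F}]=\frac{\E[\tr(G^{-1}G')\one_{\mathcal F}]}{2s}
=\frac n{2s}\E[(\zeta_1-\delta)H_{11}(S)]+O(e^{-cn}).
\]
We have $q_1(S)=(1+\delta\zeta_1)Q$, where $Q=w_{1,S}^T(G^{(1)})^{-1}w_{1,S}$ is
independent of $\zeta_1$. By \eqref{lev} and \eqref{zeta},
\[
\E[(\zeta_1-\delta)H_{11}(S)]=-\delta(1-\delta^2)\,\E\frac{Q^2}{(1+Q)^2-\delta^2Q^2}.
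\]
The last integrand is bounded, and $Q\asymp|w_{1,S}|^2/n$ on $\mathcal F^{(1)}$.
So its expectation is of exact order $s^2/n^2$. This proves \eqref{Dclaim}.

\emph{The Lasso.}
Consider the vector $b$ supported on $S$ with
\[
b_S=\beta^0_S+G^{-1}(\bx_S^T\eps-n\lambda\sqrt s\,v).
\]
Since $|b-\beta^0|=O_P(\rho)$, all entries of $b_S$ are positive with probability
tending to one. Its residual is
\[
r'=(I-H(S))\eps+n\lambda\sqrt s\,\bx_SG^{-1}v ,
\]
and $X_k^Tr'=n\lambda$ for $k\in S$.

We have $\E|\bx_S^Tz|^2\le Cns$, so $|H(S)z|^2=O_P(s)$ and
$z^TH(S)\eps=O_P(\sqrt s)$. With $\mu_n=A\sqrt{sL}\,m_n\asymp\kappa$,
\eqref{Dclaim} gives
\begin{equation}\label{bias}
z^Tr'/\sqrt n=z^T\eps/\sqrt n-\mu_n+O_P(\rho).
\end{equation}
In particular, $X_1^Tr'=O_P(\sqrt n)=o_P(n\lambda)$. The columns $X_k$ with
$k>s+1$ are standard Gaussian and independent of $r'$. With probability tending to
one, $|r'|\le2\sqrt n$ and, taking $A_0>4$,
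\[
\max_{k>s+1}|X_k^Tr'|\le4\sqrt{nL}<n\lambda .
\]
So $b$ satisfies the KKT conditions, strictly outside $S$. Hence $\hbeta=b$,
$r=r'$ and $\hbeta_1=\beta_1^0=0$ with probability tending to one. Finally,
$n/(n-s)\to1$, and $\sqrt n\,\widehat{s.e.}_a\to1$ in probability by Theorem
\ref{th.main}. Theorem \ref{th.lower} follows from \eqref{bias}. \hfill$\Box$

\paragraph{Proof of Corollary \ref{cor.iff}.}
Sufficiency follows from Theorem \ref{th.main} and $\omega\le Cs$.

If the condition fails, then along a subsequence
$\min(\bar\omega,s)\ge\kappa_0\sqrt n/\rho$ for some $\kappa_0>0$. Use the design
\eqref{mix} with $\delta s=\kappa\sqrt n/\rho$ for a small fixed $\kappa>0$. Then
$\delta\le1/2$. Since $\sqrt s=o(\sqrt n/\rho)$, we also have
$\omega\le C(\sqrt s+\delta s)\le\bar\omega$ for large $n$.

Put $t=\Phi^{-1}(1-\alpha/2)$. By Theorem \ref{th.lower}, the coverage of both
intervals along the subsequence is
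\[
\Phi(t+\mu_n)-\Phi(-t+\mu_n)+o(1).
\]
Since $\mu_n\ge c\kappa$, its limit superior is strictly less than $1-\alpha$.
\hfill$\Box$

\end{document}
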